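\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exe}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\br}{\mathbf R}
\newcommand{\bc}{\mathbf C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\mn}[1]{\Vert#1\Vert}
\newcommand{\w}[1]{\langle#1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Local isometric embedding]{Smooth Local Isometric Embedding\\ in Dimensions Four and Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

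\begin{abstract}
We prove that every $C^\infty$ Riemannian manifold of dimension $n=4$ or $5$ has, near each of its points, a $C^\infty$ isometric embedding in $\br^{n(n+1)/2}$. No assumption is made on the curvature. In dimension five the linearized system may have double characteristics. We choose the third order jet of the embedding so that the subprincipal symbol there has one eigenvalue of each sign, and obtain solvability from a multiplier estimate. The nonlinear iteration is carried out in the appendix.
\end{abstract}

\maketitle

\section{Introduction}

We shall study the local solvability of the system
\begin{equation}\label{isom}
\Phi(u)=g,\qquad \Phi(u)_{ij}=\partial_iu\cdot\partial_ju,
\end{equation}
where $g$ is a $C^\infty$ Riemannian metric near the origin in $\br^n$ and $u$ takes values in $\br^d$. The solutions are the isometric immersions of $g$, and they are embeddings of small neighborhoods. The system is determined when $d=n(n+1)/2$, and Schl\"afli's problem from 1873 asks whether it then always has a local solution. For analytic metrics this was proved by Janet and Cartan. For $C^\infty$ metrics it is classical that $n$ additional dimensions suffice, see \cite{Gr} and \cite{HH}. From now on $d=n(n+1)/2$.

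For surfaces there are many existence theorems under conditions on the zeros of the Gauss curvature, see \cite{HH} and \cite{HK1}. Some condition is needed: a $C^\infty$ metric with no smooth local isometric immersion in $\br^3$ has recently been constructed in \cite{OAI}.

The study of higher dimensions was begun by Bryant, Griffiths and Yang \cite{BGY}. They reduced the linearization of \eqref{isom} to a first order $n\times n$ system and examined its characteristic variety. For $n=3$, their work and that of Nakamura and Maeda \cite{NM} and Goodman and Yang \cite{GY} gives an embedding if the curvature tensor is nonzero at the point, see also \cite{CCSWY}. Poole \cite{Po} treated the case where the curvature vanishes but its covariant derivative does not. For $n=4$, the results of \cite{BGY,GY,NM} give an embedding under a genericity condition on the curvature, which makes the system of real principal type. For $n\ge5$ the characteristic variety acquires singular points, see \cite{BGY} and Han and Khuri \cite{HK2}. We do not know of any previous existence theorem for an open set of $C^\infty$ metrics in these dimensions.

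To describe the singular points that we can handle, let $M(x,\xi)$ be a real $n\times n$ matrix which is smooth in $x$ and linear in $\xi$. We write $\adj M$ for the adjugate matrix, so that $(\adj M)M=(\det M)I$. The Poisson bracket is
$$\{a,b\}=\sum_k\partial_{\xi_k}a\,\partial_{x_k}b-\partial_{x_k}a\,\partial_{\xi_k}b,$$
with this order of the factors also for matrices, and $H_pa=\{p,a\}$.

Suppose that $M(0,\xi_0)$ has corank two, where $|\xi_0|=1$. We choose constant bases in the source and the target so that $M(0,\xi_0)=\diag(0,I_{n-2})$. Near $(0,\xi_0)$ the corresponding blocks define the $2\times2$ symbol
\begin{equation}\label{schur}
m=M_{11}-M_{12}M_{22}^{-1}M_{21}.
\end{equation}
The brackets of its entries at $(0,\xi_0)$ determine a $2\times2$ matrix $\Omega_0$ and a linear map $F$ on the $2\times 2$ matrices:
\begin{equation}\label{OF}
\Omega_0=\{\adj m,m\},\qquad F(X)=\sum_{i,j}\frac{\partial\det X}{\partial X_{ij}}\,\{m_{ij},m\}.
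\end{equation}
The matrix $\Omega_0$ has trace zero, and $\Omega_0/2i$ is the subprincipal symbol of the composition $(\adj m)^wm^w$ of Weyl operators. The map $F$ is the linearized action of $H_{\det m}$ on $m$. A change of bases replaces $\Omega_0$ and $F$ by nonzero multiples of similar maps.

\begin{defn}\label{admdef}
We call $\xi_0$ a \emph{hyperbolic crossing} if the eigenvalues of both $\Omega_0$ and $F$ are real, simple and nonzero. We call $M$ \emph{admissible} if $\partial_\xi\det M\ne0$ at all real zeros of $\det M(0,\xi)$ on the unit sphere, except for a finite number of hyperbolic crossings.
\end{defn}

\begin{exe}
For
$$m=\begin{pmatrix}x_1\xi_5&\xi_2\\ \xi_3+tx_2\xi_5&\xi_1\end{pmatrix}$$
and $\xi_0=(0,0,0,0,1)$ we get $\Omega_0=\diag(1-t,t-1)$, and the eigenvalues of $F$ are $\pm1$ and $\pm t$. The crossing is hyperbolic when $0<|t|<1$.
\end{exe}

We shall prove that systems with admissible symbol are locally solvable, with estimates that are stable under perturbation. We shall also construct a formal isometric embedding of the Euclidean metric whose linearization is admissible. Since every metric is almost Euclidean on a small scale, this gives our main result.

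\begin{thm}\label{mainthm}
Let $(X,g)$ be a $C^\infty$ Riemannian manifold of dimension $n=4$ or $5$. Then every point of $X$ has a neighborhood with a $C^\infty$ isometric embedding in $\br^{n(n+1)/2}$.
\end{thm}

Thus the genericity condition can be dropped in dimension four, and Schl\"afli's problem has a positive answer in $\br^{10}$ and $\br^{15}$.

The idea of the estimate comes from Dencker's work \cite{De} on scalar operators with double characteristics. His multiplier has two terms. The first is a substitute for the sign of the imaginary part of the subprincipal symbol. The second is linear in $x$, and its bracket with the principal symbol is positive away from the double characteristics. We use the same decomposition. In our case the first term is an indefinite symmetric matrix, because $\Omega_0$ has eigenvalues of both signs, and the second term is built from $x\cdot\partial_\xi\det M$. No theorem of \cite{De} is needed. That a nonvanishing imaginary subprincipal symbol can give solvability at double characteristics goes back to Mendoza and Uhlmann \cite{MU}.

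The second fundamental form of our model comes from a linear functional on quartics that is nonnegative on squares but is not a sum of point evaluations. Functionals of this kind are behind Hilbert's theorem on sums of squares, and our construction follows Blekherman \cite{Bl}.

\begin{rem}
The theorem does not settle the other dimensions. For $n\le3$ there are no such functionals, by Hilbert's theorem. For $n\ge6$ the crossings of a generic symbol are no longer isolated, and our choice of the third order jet does not make all of them hyperbolic.
\end{rem}

\section{The Preparation}\label{prep}

Let $N=n(n-1)/2$, so that $d=n+N$. An immersion $u$ is called \emph{nondegenerate} if the vectors $\partial_iu$ and $\partial_i\partial_ju$ span $\br^d$. They then satisfy exactly $n$ independent relations
\begin{equation}\label{rel}
\sum_{i,j}A_a^{ij}\partial_i\partial_ju=\sum_k\Gamma_a^k\partial_ku,\qquad a=1,\dots,n,
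\end{equation}
with symmetric matrices $A_a$. Near a given nondegenerate jet we can take $A_a$ and $\Gamma_a$ to be smooth functions of $(\partial u,\partial^2u)$.

We recall the reduction in \cite{BGY}. The linearized equation $\Phi'(u)y=f$ is equivalent to the existence of $v$ with
\begin{equation}\label{alg}
\partial_iu\cdot y=v_i,\qquad 2\,\partial_i\partial_ju\cdot y=\partial_iv_j+\partial_jv_i-f_{ij}.
\end{equation}
For given $v$ these are linear algebraic equations for $y$. By \eqref{rel} they are solvable if and only if
\begin{equation}\label{Ldef}
(Lv)_a:=\sum_{i,j}A_a^{ij}\partial_iv_j-\sum_k\Gamma_a^kv_k=\frac12\sum_{i,j}A_a^{ij}f_{ij}.
\end{equation}
The solution $y$ is then linear in $(v,\partial v,f)$, with coefficients that are smooth functions of $(\partial u,\partial^2u)$.

We regard $A=(A_1,\dots,A_n)$ as a vector valued symmetric bilinear form $A(\zeta,\eta)$, and we put $A_w=\sum w_aA_a$. The principal symbol $M$ of $iL^*$ is given by
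\begin{equation}\label{Mdef}
v\cdot M(x,\xi)w=A_w(\xi,v).
\end{equation}
The goal of this section is the following result.

\begin{prop}\label{prepprop}
If $n=4$ or $5$, there is a $C^\infty$ map $u_*:\br^n\to\br^{n+N}$ which is nondegenerate at $0$, such that $\Phi(u_*)-I$ vanishes of infinite order at $0$ and the symbol \eqref{Mdef} is admissible.
\end{prop}

We start with the value of $A$ at the origin, and we allow complex coefficients for the moment. For $\xi\ne0$ let
$$\cK=\{v:A(\xi,v)=0\},\qquad \cC=\{w:A_w(\xi,\cdot)=0\}.$$
These spaces have the same dimension, which we call the corank of $\xi$. Assume that it is two. For $z\in\bc^n$ we define a bilinear form $m_z$ on $\cK\times\cC$ and a linear form $q(z)$ on $\cC$ by
$$m_z(v,w)=A_w(z,v),\qquad q(z)(w)=A_w(z,z).$$
Both depend only on $z$ modulo $\xi$. Given $0\ne v_0\in\cK$, let $Y=\{z:m_z(v_0,\cdot)=0\}$. For $z\in Y$ we can write $m_z=\lambda\otimes a(z)$, where $a(z)\in\cC^*$ and $\lambda$ is a fixed nonzero linear form on $\cK$ with $\lambda(v_0)=0$.

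\begin{lem}\label{generic}
Let $n=4$ or $5$. All $A$ outside a proper algebraic subset have the following properties.
\begin{itemize}
\item[(i)] The set $Z=\{([\zeta],[\eta]):A(\zeta,\eta)=0\}\subset\mathbf P^{n-1}\times\mathbf P^{n-1}$ is irreducible, and the $n$ equations have independent differentials on $Z$.
\item[(ii)] Every $\xi\ne0$ has corank at most one if $n=4$, and at most two if $n=5$.
\item[(iii)] If $\xi$ has corank two, then $z\mapsto m_z$ has rank four. For some $v_0$, neither $a(z)\wedge q(z)$ nor $q(z)\wedge q(z')$ vanishes identically for $z,z'\in Y$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\zeta\odot\eta=(\zeta\otimes\eta+\eta\otimes\zeta)/2$, which is nonzero when $\zeta,\eta\ne0$. The morphism $([\zeta],[\eta])\mapsto[\zeta\odot\eta]$ has finite fibers, so its image has dimension $2n-2>n$. By Bertini's theorems, the preimage of a generic linear subspace of codimension $n$ is a transversal intersection and is irreducible, see \cite[Theorem 3.3.1]{La} for the irreducibility. This gives (i).

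For fixed $\xi\ne0$, the linear map $A\mapsto A(\xi,\cdot)$ is onto the $n\times n$ matrices. Hence the pairs $(A,[\xi])$ of corank $r$ form an irreducible variety of codimension $r^2$. Its projection to the space of all $A$ is not dense when $r^2>n-1$, which gives (ii).

If $n=5$ and $r=2$, this variety has the same dimension as the space of all $A$. The conditions in (iii) are Zariski open, so it suffices to find one pair which satisfies them. Take the quadratic forms
$$A=(\xi_2^2+2\xi_3\xi_4,\ \ \xi_3^2+2\xi_2\xi_5,\ \ \xi_1^2,\ \ 2\xi_1\xi_4,\ \ 2\xi_1\xi_5)$$
and the point $e_1$. Then $\cK$ is spanned by $e_2,e_3$, the space $\cC$ is spanned by $e_1,e_2$, and
$$m_z=\begin{pmatrix}z_2&z_5\\z_4&z_3\end{pmatrix}.$$
For $v_0=e_2$ we get $Y=\{z_2=z_5=0\}$, $a(z)=(z_4,z_3)$ and $q(z)=(2z_3z_4,z_3^2)$. The two components of $q$ are linearly independent, and $a\wedge q=-z_3^2z_4$.
\end{proof}

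Let $A$ be real and as in the lemma. Since $\dim Z=n-2$, we have $\det M(0,\xi)\not\equiv0$. Suppose that $\xi$ has corank one, with $\cK$ and $\cC$ spanned by $\eta$ and $w$. Then $\partial_\xi\det M$ is a nonzero multiple of $A_w(\cdot,\eta)$. This form is nonzero by (i), because $A_w(\xi,\cdot)=0$.

If $\xi$ has corank two, then the differential of \eqref{schur} at $(0,\xi)$ is the differential of $A_w(\xi,v)$ with $v\in\cK$ and $w\in\cC$ held fixed. By (iii), the points of corank two on the real unit sphere are therefore isolated, and so finite in number. At such a point we can take $v_0$, $z$ and $z'$ real in (iii).

Next we show that a generic $A$ can occur for a flat metric.

\begin{lem}\label{flat}
Let $n=4$ or $5$. There is a nonempty open set of real $A$ with the following property. There are vectors $h_{ij}=h_{ji}\in\br^N$ spanning $\br^N$, such that $h_{ij}\cdot h_{kl}$ is symmetric in all four indices and $A_1,\dots,A_n$ is a basis for the symmetric solutions of $\sum A^{ij}h_{ij}=0$.
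\end{lem}

\begin{proof}
Let $\w{a,b}$ be the mean value of $ab$ over the cube $\{\pm1\}^n$. On the cube, the quadratic forms restrict to the span of the $N+1$ orthonormal functions $1$ and $\xi_i\xi_j$, $i<j$. Put $f=\xi_n^2+\sum_{i<j}\xi_i\xi_j$. Then $\w{f,f}=N+1$, and $\w{a,f}=a(1,\dots,1)$ for every quadratic form $a$. Define a linear functional on quartic forms by
$$\ell_0(c)=\w{c,1}-c(1,\dots,1)/(N+1).$$
For quadratic forms $a$ and $b$ we find that
$$\ell_0(ab)=\w{a,b}-\w{a,f}\w{b,f}/\w{f,f}.$$
This bilinear form is positive semidefinite of rank $N$, and its kernel has the basis
$$A^0=(\xi_1^2-\xi_n^2,\ \dots,\ \xi_{n-1}^2-\xi_n^2,\ f).$$
The common complex zeros of the first $n-1$ forms are the multiples of points of the cube. On the cube we have $2f=(\sum\xi_i)^2-(n-2)\ne0$, since $2$ and $3$ are not squares. Thus $A^0$ has no nontrivial complex zero, and neither has any nearby $A$.

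Such an $A$ is a regular sequence, so the space $I_4(A)$ of quartic forms in the ideal that it generates has dimension independent of $A$. Consequently $I_4(A)$ depends continuously on $A$. Since $\ell_0$ annihilates $I_4(A^0)$, we can choose $\ell_A$ annihilating $I_4(A)$ so that $\ell_A\to\ell_0$ as $A\to A^0$.

The bilinear form $\ell_A(ab)$ is defined on a space of dimension $N+n$. It has $A_1,\dots,A_n$ in its kernel, and it has $N$ positive eigenvalues when $A$ is close to $A^0$. It is therefore positive semidefinite with exactly this kernel. We obtain the lemma by writing $\ell_A(\xi_i\xi_j\xi_k\xi_l)=h_{ij}\cdot h_{kl}$.
\end{proof}

We now fix a real $A$ which satisfies both lemmas, together with $h$. A real symmetric matrix is annihilated by all $A_a$ if and only if it has the form $(\nu\cdot h_{ij})$, and then $\nu\in\br^N$ is unique. In particular, if $A(\zeta,\eta)=0$ we can write
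$$\zeta\odot\eta=\nu(\zeta,\eta)\cdot h.$$
Here $\nu(\zeta,\eta)$ is the restriction of a bilinear map, and it is nonzero when $\zeta,\eta\neq0$. Let $\cT$ be the linear span of the $\br^N$ valued cubic polynomials
\begin{equation}\label{wave}
T_{\zeta,\eta}(x)=\nu(\zeta,\eta)(\zeta\cdot x)^3/6,\qquad \zeta,\eta\in\br^n,\quad A(\zeta,\eta)=0.
\end{equation}

\begin{lem}\label{formal}
For every $T\in\cT$ there is a $C^\infty$ map $u=(x+\phi,\psi)$ into $\br^n\times\br^N$, with
$$\phi=O(|x|^3),\qquad \psi=\tfrac12\sum h_{ij}x_ix_j+T+O(|x|^4),$$
such that $\Phi(u)-I$ vanishes of infinite order at $0$.
\end{lem}

\begin{proof}
By Borel's lemma it suffices to find the homogeneous terms $\phi^{(k)}$ and $\psi^{(k)}$ of the Taylor series. The equation is
$$\partial_i\phi_j+\partial_j\phi_i+\partial_i\phi\cdot\partial_j\phi+\partial_i\psi\cdot\partial_j\psi=0.$$
By the symmetry in Lemma~\ref{flat}, its terms of degree two vanish for
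$$\phi_j^{(3)}=-\tfrac16\sum_{k,l,i}(h_{jk}\cdot h_{li})x_kx_lx_i.$$
For $k\ge3$ put $v_j=\phi_j^{(k+1)}+\partial_j\psi^{(2)}\cdot\psi^{(k)}$. The terms of degree $k$ give
\begin{equation}\label{degk}
\partial_iv_j+\partial_jv_i-2h_{ij}\cdot\psi^{(k)}=f^{(k)}_{ij},
\end{equation}
where $f^{(k)}$ is determined by the earlier terms and $f^{(3)}=0$.

For $\psi^{(3)}=T_{\zeta,\eta}$, equation \eqref{degk} is solved by $v=\eta(\zeta\cdot x)^4/24$. By linearity it can be solved with $\psi^{(3)}=T$. For $k\ge4$, a solution $\psi^{(k)}$ exists if $\sum A_a^{ij}(2\partial_iv_j-f^{(k)}_{ij})=0$ for all $a$. This is a square system for $v$ with constant coefficients, and its determinant is a nonzero form of degree $n$. The corresponding scalar operator maps the forms of degree $k+n$ onto those of degree $k$. Applying the adjugate system, we obtain a solution $v$ of degree $k+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prepprop}]
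The map in Lemma~\ref{formal} is nondegenerate at $0$. In \eqref{rel} we can take $A(0)=A$, and then $\Gamma(0)=0$. If there is no real point of corank two, which is always the case when $n=4$, we take $T=0$ and are done. Otherwise we have to choose $T$ so that all these points are hyperbolic crossings.

Let $\xi$ be one of them. Differentiating the last $N$ components of \eqref{rel} at $0$ gives
$$\sum_{i,j}(\partial_kA_w^{ij})\,h_{ij}=-\sum_{i,j}A_w^{ij}\,\partial_i\partial_j\partial_kT.$$
For $v\in\cK$ we take the scalar product with $\nu(\xi,v)$. This gives $\partial_xm(v,w)$ as a linear function of $T$, while $\partial_\xi m(v,w)=A_w(\cdot,v)$. Thus the antisymmetric $4\times4$ matrix $\omega_\xi(T)$ of brackets of the entries of $m$ is linear in $T$. For $T=T_{\zeta,\eta}$ we find that $\partial_xm=-\beta\zeta$, so that
\begin{equation}\label{ab}
\{m_{ij},m_{kl}\}=\beta_{ij}\alpha_{kl}-\alpha_{ij}\beta_{kl},
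\end{equation}
where $\alpha$ and $\beta$ are the matrices of the bilinear forms
$$\alpha(v,w)=A_w(\zeta,v),\qquad \beta(v,w)=\big(\nu(\xi,v)\cdot\nu(\zeta,\eta)\big)A_w(\zeta,\zeta)$$
on $\cK\times\cC$. The main point is that $\beta$ has rank at most one, whichever crossing $\xi$ we consider.

Let $[X,X']=\operatorname{tr}((\adj X)X')$. This is a symmetric bilinear form of signature $(2,2)$ on the $2\times2$ matrices, with $[X,X]=2\det X$. Put $\sigma_\xi=[\alpha,\beta]$. Since $(\adj\alpha)\beta+(\adj\beta)\alpha=\sigma_\xi I$, we get from \eqref{OF} and \eqref{ab} that
$$\Omega_0=\sigma_\xi I-2(\adj\alpha)\beta,\qquad F(X)=[X,\beta]\alpha-[X,\alpha]\beta.$$
Assume that $\sigma_\xi\ne0$. The matrix $(\adj\alpha)\beta$ has eigenvalues $\sigma_\xi$ and $0$, so $\Omega_0$ has eigenvalues $\pm\sigma_\xi$. As $[\beta,\beta]=0$, the plane spanned by $\alpha$ and $\beta$ has signature $(1,1)$, and $F$ has eigenvalues $\pm\sigma_\xi$ there. On the orthogonal plane, which also has signature $(1,1)$, we have $F=0$.

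Now let $T$ be close to $T_{\zeta,\eta}$. The eigenvalues of $\Omega_0$ and the two large eigenvalues of $F$ remain real, simple and nonzero. The map $F$ is always antisymmetric for $[\cdot,\cdot]$, and its two small eigenvalues belong to an invariant plane of signature $(1,1)$. Hence they are real and opposite. They are nonzero if $\det\omega_\xi(T)\ne0$. It therefore suffices to prove the following for each $\xi$:
\begin{itemize}
\item[(a)] the bihomogeneous polynomial $\sigma_\xi(\zeta,\eta)$ does not vanish identically on $Z$;
\item[(b)] the polynomial $\det\omega_\xi$ does not vanish identically on $\cT$.
\end{itemize}
In fact, $Z$ is smooth and irreducible and has real points, so its real points are Zariski dense. By (a) we can choose a real $(\zeta,\eta)$ at which all the finitely many $\sigma_\xi$ are nonzero. By (b), a generic $T\in\cT$ close to $T_{\zeta,\eta}$ then makes all crossings hyperbolic.

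To prove (a) and (b), take a real $v_0$ as in Lemma~\ref{generic}(iii) and a real $z\in Y$. Then $A(z,v_0)$ is annihilated by $\cC$, so it lies in the range of $A(\xi,\cdot)$. By Lemma~\ref{generic}(i) there is a real curve of solutions of $A(\zeta,\eta)=0$ with
$$\zeta=\xi+tz+O(t^2),\qquad \eta=v_0+O(t).$$
Since $A_w(\xi,\cdot)=0$ for $w\in\cC$, we have along this curve
$$\alpha=t\,\lambda\otimes a(z)+O(t^2),\qquad \beta=t^2\lambda'\otimes q(z)+O(t^3),$$
where $\lambda'(v)=\nu(\xi,v)\cdot\nu(\xi,v_0)$. Now $\lambda(v_0)=0<\lambda'(v_0)$, so $\lambda,\lambda'$ is a basis of $\cK^*$. Up to a nonzero constant factor we obtain $\sigma_\xi=t^3a(z)\wedge q(z)+O(t^4)$, which proves (a).

Next choose $z,z'\in Y$ with $q(z)\wedge q(z')\ne0$. Then $z$ and $z'$ are linearly independent modulo $\xi$, so $a(z)\wedge a(z')\ne0$. For small $t\ne0$, the four matrices $\alpha,\beta,\alpha',\beta'$ given by the two curves are therefore linearly independent. By \eqref{ab}, $\omega_\xi$ is nondegenerate at the sum of the two polynomials \eqref{wave}. This proves (b) and the proposition.
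\end{proof}

\section{The microlocal estimate}\label{micro}

In this section we state the basic estimate and derive Theorem~\ref{mainthm} from it. Let $B_r$ be the open ball of radius $r$ centered at $0$. We write $\mn{v}$ for the $L^2$ norm, $\mn v_{(s)}$ for the norm in $H^s(\br^n)$, and $|L|_j$ for the $C^j$ norm of the coefficients of $L$.

Let $L_*$ be a real first order $n\times n$ system with coefficients in $C_0^\infty(B_1)$, such that the principal symbol $M_*$ of $iL_*^*$ is admissible. Let $\cU$ be the set of real first order systems $L$ with coefficients in $C_0^\infty(B_1)$ and $|L-L_*|_k\le\varepsilon$. The numbers $k$ and $\varepsilon$ are fixed by the next proposition. We put $P=iL^*$ and denote its principal symbol by $M$.

\begin{prop}\label{mainprop}
There exist $r>0$, $\varepsilon>0$ and an integer $k\ge n+4$ with the following property. For every $R$ there is a constant $C_R$ such that
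\begin{equation}\label{mainest}
\mn v\le C_R\big(\mn{Pv+b(x,D)v}+\mn v_{(-1/2)}\big),\qquad v\in C_0^\infty(B_r),
\end{equation}
whenever $L\in\cU$ and $b\in S^0_{1,0}$ is a complex matrix symbol whose seminorms of order $\le k$ are bounded by $R$.
\end{prop}

The proof will be given in Section~\ref{mult}. Observe that $r$ does not depend on $R$. This is the reason why we get $C^\infty$ solutions in a fixed neighborhood.

\begin{prop}\label{solvprop}
For every sufficiently small $\delta>0$ and every integer $s\ge1$ there is a constant $C_s$ with the following property. If $L\in\cU$, $\Lambda\ge C_s$ and $|L|_{s+k}\le\Lambda^s$, then for every real $f\in H^s$ there is a real $v\in H^s$ with $Lv=f$ in $B_\delta$ and
\begin{equation}\label{tame}
\mn v+\Lambda^{-s}\mn v_{(s)}\le C_s\big(\mn f+\Lambda^{-s}\mn f_{(s)}\big).
\end{equation}
\end{prop}

\begin{proof}[Proof that Proposition~\ref{mainprop} gives Proposition~\ref{solvprop}]
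For functions supported in $B_{2\delta}$ we have $\mn v_{(-1/2)}\le o(1)\mn v$ as $\delta\to0$. Taking $b=0$ in \eqref{mainest}, we can therefore fix $\delta<r/2$ so that
\begin{equation}\label{base}
\mn v\le C\mn{Pv},\qquad v\in C_0^\infty(B_{2\delta}),\quad L\in\cU.
\end{equation}
Let $\mu(\xi)=(1+|\xi|^2/\Lambda^2)^{s/2}$. We shall prove that
\begin{equation}\label{dual}
\mn{\mu(D)^{-1}\varphi}\le C_s\mn{\mu(D)^{-1}P\varphi},\qquad\varphi\in C_0^\infty(B_\delta).
\end{equation}
The Hahn--Banach theorem then gives a solution of $Lv=f$ in $B_\delta$ with $\mn{\mu(D)v}\le C_s\mn{\mu(D)f}$. Its real part satisfies \eqref{tame}.

For $\Lambda\ge1$ we have
\begin{equation}\label{taylor}
\left|\frac{\mu(\eta)}{\mu(\eta+\zeta)}-1+\zeta\cdot\partial\log\mu(\eta)\right|\le\frac{C_s\,\mu(\zeta)|\zeta|^2}{(\Lambda+|\eta|)^2}.
\end{equation}
When $2|\zeta|\le\Lambda+|\eta|$ this is Taylor's formula. Otherwise it follows from $1\le\mu(\eta+\zeta)$ and $\mu(\eta)\le C_s\mu(\zeta)$. Every coefficient $c$ of $P$ satisfies
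$$\int|\wh c(\zeta)|\,\mu(\zeta)(1+|\zeta|)^2\,d\zeta\le C_s\big(|L|_k+\Lambda^{-s}|L|_{s+k}\big)\le C_s'.$$
Applying Schur's test to the kernels in the frequency variables, we obtain
\begin{equation}\label{conj}
\mu(D)^{-1}P\mu(D)=P+b(x,D)+\mathcal R,\qquad b=i\,\partial_xM\cdot\partial_\xi\log\mu,
\end{equation}
where $\mathcal R$ has norm at most $C_s/\Lambda$ on $L^2$. The seminorms of $b$ of order $\le k$ involve one more derivative of the coefficients than \eqref{mainest} requires. We therefore increase $k$ by one in the definition of $\cU$; Proposition~\ref{mainprop} remains valid for this smaller set. Then the required seminorms of $b$ are bounded by a constant depending only on $s$. Since $|\partial\log\mu|\le s/\Lambda$, we also have $\mn{b(x,D)v}_{(-1)}\le C_s\mn v/\Lambda$.

Let $v=\mu(D)^{-1}\varphi$, and fix $\chi\in C_0^\infty(B_{2\delta})$ equal to $1$ near $\overline B_\delta$. The kernel of $\mu(D)^{-1}$ is a Bessel kernel on the scale $1/\Lambda$, so away from the diagonal it decays exponentially with all its derivatives. Hence
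$$\mn{(1-\chi)v}_{(1)}\le C_s\Lambda^{-1}\mn\varphi_{(-s)}\le C_s\Lambda^{-1}\mn v.$$
With \eqref{conj} this gives
\begin{equation}\label{approx}
\mn{(P+b(x,D))\chi v}\le\mn{\mu(D)^{-1}P\varphi}+C_s\Lambda^{-1}\mn v.
\end{equation}
We apply \eqref{mainest} to $\chi v$ and find for large $\Lambda$ that
\begin{equation}\label{rem}
\mn v\le C_s\big(\mn{\mu(D)^{-1}P\varphi}+\mn{\chi v}_{(-1/2)}\big).
\end{equation}

If \eqref{dual} fails for every choice of $C_s$, then there are $\Lambda_j\to\infty$, $L_j$ and $\varphi_j$ satisfying the hypotheses, such that $\mn{v_j}=1$ and $\mn{\mu_j(D)^{-1}P_j\varphi_j}\to0$. After passing to a subsequence, the coefficients of $P_j$ converge in $C^1$ to those of an operator $P_\infty$. We may also assume that $\chi v_j\to v$ weakly in $L^2$ and strongly in $H^{-1/2}$. Then $v\ne0$ by \eqref{rem}, and $P_\infty v=0$ by \eqref{approx} and the bound for $b(x,D)$. The estimate \eqref{base} holds for $P_\infty$, and by Friedrichs' lemma it applies to $v$, which has compact support in $B_{2\delta}$. Thus $v=0$, and this contradiction proves \eqref{dual}.
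\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $u_*$ be given by Proposition~\ref{prepprop}. In the appendix we deduce from Proposition~\ref{solvprop} that every smooth metric sufficiently close to $\Phi(u_*)$ on $B_\delta$ is induced by a smooth map into $\br^d$, see Theorem~\ref{appthm}.

Choose coordinates on $X$ centered at the given point, so that $g_{ij}(0)=\delta_{ij}$, and put $g^\kappa_{ij}(x)=g_{ij}(\kappa x)$. Let $\chi\in C_0^\infty(B_1)$ be equal to $1$ near $0$, and let
$$\wt g=\Phi(u_*)+\chi(x/t)\big(I-\Phi(u_*)\big)+\chi(x/t)(g^\kappa-I).$$
The second term tends to $0$ in $C^\infty$ as $t\to0$, because $I-\Phi(u_*)$ vanishes of infinite order at $0$. For fixed $t$, the third term tends to $0$ in $C^\infty$ as $\kappa\to0$. Taking first $t$ and then $\kappa$ small, we obtain $u\in C^\infty$ with $\Phi(u)=\wt g$ in $B_\delta$. Since $\wt g=g^\kappa$ near $0$, the map $\kappa u(x/\kappa)$ is an isometric immersion of $g$ near $0$. It is an embedding of a smaller neighborhood.
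\end{proof}

\section{The weight function}\label{weight}

In this section we construct the two symbols from which the multiplier is built. Put
$$p=|\xi|^{1-n}\det M,\qquad \wt M=|\xi|^{1-n}\adj M,\qquad \Omega=\{\wt M,M\}.$$
Thus $\wt MM=pI$, the symbol $p$ is homogeneous of degree one, and $\wt M$ and $\Omega$ are homogeneous of degree zero.

\begin{lem}\label{weightlem}
There exist positive constants $r$, $\varepsilon$, $C$ and a smooth real symmetric matrix $S(\xi)$, homogeneous of degree zero, with the following property. If the coefficients of $M-M_*$ have $C^2$ norm at most $\varepsilon$, then there is a real function $G(x,\xi)$ on $|x|\le2r$, homogeneous of degree zero, such that $\varrho=H_pG$ satisfies
\begin{gather}
|G|+|\wt M|^2\le C\varrho,\label{Gest}\\
\re\w{(S\Omega-H_pS)w,w}\ge1-C\varrho\label{Sest}
\end{gather}
whenever $|x|\le2r$, $|\xi|=1$, $w\in\bc^n$, $|w|=1$ and $M(x,\xi)w=0$. Here $G$ is a fixed smooth function of $x$, $\xi$ and the values at $x$ of the coefficients of $M$.
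\end{lem}

\begin{proof}
Let $\xi^j$ be the crossings of $M_*$ on the unit sphere. Near $(0,\xi^j)$ we define $m$ by \eqref{schur}, in bases chosen for $M_*$, and put $\wh m=m/|\xi|$. The two conditions in Definition~\ref{admdef} do not depend on these bases. We have
$$M=\begin{pmatrix}I&M_{12}M_{22}^{-1}\\0&I\end{pmatrix}\begin{pmatrix}m&0\\0&M_{22}\end{pmatrix}\begin{pmatrix}I&0\\M_{22}^{-1}M_{21}&I\end{pmatrix},$$
and the adjugate of the middle factor is
$$\diag(\det M_{22}\,\adj m,\ \det m\,\adj M_{22}).$$
It follows that $|\wt M|\le C|\wh m|$. It also follows that the differential of $\adj M_*$ at $(0,\xi^j)$ is $\diag(d(\adj m),0)$. Hence, for $M_*$ at this point, $\Omega$ preserves the two-dimensional kernel of $M_*$ and acts on it as a nonzero multiple of $\Omega_0$. Returning to the original basis only conjugates $\Omega$ and multiplies it by a nonzero constant.

Let $e_+$ and $e_-$ be real eigenvectors in this kernel, with positive and negative eigenvalue. Choose a real symmetric matrix $S_j$ with $\pm S_je_\pm\cdot e_\pm$ large and $S_je_+\cdot e_-=0$. Then $\re\w{S_j\Omega w,w}\ge2|w|^2$ on the complexified kernel. By compactness,
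\begin{equation}\label{Sj}
\re\w{S_j\Omega w,w}\ge|w|^2\qquad\text{when } Mw=0,
\end{equation}
if $(x,\xi/|\xi|)$ is close to $(0,\xi^j)$ and $M$ is close to $M_*$.

We have $p=e\det\wh m$, where $e\ne0$ is homogeneous of degree one. Therefore
$$H_p\wh m=e\{\det\wh m,\wh m\}+(\det\wh m)\{e,\wh m\}=(F_j+\mathcal E)\wh m.$$
Here $F_j$ is a nonzero multiple of the map $F$ at the crossing. The norm of $\mathcal E$ is as small as we please when $(x,\xi/|\xi|)$ is close to $(0,\xi^j)$ and $M$ is close to $M_*$. Since $F_j$ is diagonalizable with real nonzero eigenvalues, there is a quadratic form $Q_j$ with $dQ_j(X)(F_jX)\ge2|X|^2$. With $G_j=Q_j(\wh m)$ we get, for the same range of $(x,\xi)$ and $M$,
\begin{equation}\label{Gj}
H_pG_j\ge|\wh m|^2,\qquad |G_j|\le C|\wh m|^2.
\end{equation}

Choose disjoint conical neighborhoods of the $\xi^j$ in which \eqref{Sj} and \eqref{Gj} hold for small $|x|$. Take cutoff functions $0\le\phi_j(\xi),\psi_j(\xi)\le1$ supported there and homogeneous of degree zero. We require that $\phi_j=1$ in an open cone $V_j\ni\xi^j$ and that $\psi_j=1$ near the support of $\phi_j$. Define
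\begin{equation}\label{SG}
S=\sum_j\phi_jS_j,\qquad G=\sum_j\psi_jG_j+K\Big(1-\sum_j\phi_j\Big)\,x\cdot\partial_\xi p.
\end{equation}
In $V_j$ we have $S=S_j$ and $G=G_j$, so \eqref{Gest} and \eqref{Sest} follow there from \eqref{Sj} and \eqref{Gj}. Outside the cones $V_j$ it is enough to prove that $\varrho\ge c>0$ when $p=0$. At $x=0$ we have
$$\varrho=\sum_jH_p(\psi_jG_j)+K\Big(1-\sum_j\phi_j\Big)|\partial_\xi p|^2.$$
Let $M=M_*$, $p=0$ and $\xi\notin\bigcup V_j$. By admissibility, $|\partial_\xi p|$ has a positive lower bound on this set. If $\xi$ is in the support of $\phi_j$, then $\varrho\ge|\wh m|^2$, and $\wh m\ne0$ since $\partial_\xi p\ne0$. At the remaining points all $\phi_j$ vanish, and $\varrho\ge1$ if $K$ is large. We fix such a $K$. Then $\varrho$ has a positive lower bound, and this persists when $|x|\le2r$ and $r$ and $\varepsilon$ are small.
\end{proof}

If there are no crossings, as for $n=4$, then $S=0$ and $G$ is a multiple of the usual multiplier $x\cdot\partial_\xi p$ for operators of real principal type.

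\section{The multiplier estimate}\label{mult}

In this section we prove Proposition~\ref{mainprop}, with $r$ and $\varepsilon$ given by Lemma~\ref{weightlem}. We use the Weyl calculus for the classes $S^m_{1,0}$, see \cite[Chapter 18]{Ho}. Homogeneous symbols are cut off near $\xi=0$. Modulo an operator of order $-1$ we can write
$$P+b(x,D)=M^w+b_1^w,$$
where $b_1-b$ is a bounded function of $x$. Thus $|b_1|\le R_1=R+C$.

The multiplier will be $E=J\wt M$, where $J$ is real symmetric and homogeneous of degree zero. Then $EM=pJ$ is real symmetric, so $(EM)^w$ is a symmetric operator. The composition formula gives
\begin{equation}\label{comm}
-2\im\big(E^w(P+b(x,D))v,v\big)=(Q^wv,v)+O(\mn v_{(-1/2)}^2),
\end{equation}
where $Q$ is the Hermitian part of $\{E,M\}+2iEb_1$.

Suppose that $Mw=0$. Differentiating $\wt MM=pI$ gives $\wt M(\partial M)w=(\partial p)w$, and so $\{E,M\}w=(J\Omega-H_pJ)w$. Hence $\w{Qw,w}=\Theta(J)$, where
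$$\Theta(J)=\re\w{(J\Omega-H_pJ+2iJ\wt Mb_1)w,w}.$$

\begin{lem}\label{poslem}
For every $R_1$ there are constants $\kappa,\tau>0$ such that
\begin{equation}\label{Jdef}
J=\kappa S-\sinh(\tau G)I
\end{equation}
satisfies $\Theta(J)\ge1$ whenever $|x|\le2r$, $|\xi|=1$, $|w|=1$ and $Mw=0$. This holds for every $M$ as in Lemma~\ref{weightlem} and every matrix $b_1$ with $|b_1|\le R_1$.
\end{lem}

\begin{proof}
The constants $C_j$ below may depend on $R_1$, but not on $\kappa$ or $\tau$. By \eqref{Gest} and \eqref{Sest} we have $\varrho\ge0$ and
$$\Theta(S)\ge1-C\varrho-CR_1\varrho^{1/2}\ge\tfrac12-C_1\varrho.$$
For the second term in \eqref{Jdef} we have
$$\Theta(-\sinh(\tau G)I)\ge\tau\varrho\cosh(\tau G)-C_2|\sinh(\tau G)|.$$
If $\tau\varrho\ge2C_2$, the right hand side is at least $\tau\varrho/2$. If $\tau\varrho\le2C_2$, then $|\tau G|\le2CC_2$ by \eqref{Gest}. In both cases the right hand side is at least $\tau\varrho/2-C_3$, where $C_3=C_2\sinh(2CC_2)$. Therefore
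$$\Theta(J)\ge\kappa/2-C_3+(\tau/2-\kappa C_1)\varrho,$$
and it suffices to take $\kappa=2(C_3+1)$ and $\tau=2\kappa C_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{mainprop}]
Let $J$ be given by \eqref{Jdef}, multiplied by a cutoff function in $x$ that is supported in $B_{2r}$ and equal to $1$ on $B_{3r/2}$. There is a constant $C_4$, depending only on $R$, such that
\begin{equation}\label{pos}
Q+C_4|\xi|^{-2}M^*M\ge\tfrac12I,\qquad |x|\le3r/2,\quad|\xi|\ge1.
\end{equation}
In fact, the left hand side depends continuously on $x$, $\xi/|\xi|$, the value of $b_1$ and the coefficients of $M$ in $C^2$. These data range over a set with compact closure, since $\cU$ is bounded in $C^3$. Lemma~\ref{poslem} holds on the closure and gives $\w{Qw,w}\ge|w|^2$ when $Mw=0$. So \eqref{pos} follows by compactness.

G\aa rding's inequality now gives, for $v\in C_0^\infty(B_r)$,
$$\tfrac14\mn v^2\le(Q^wv,v)+C\mn{M^wv}_{(-1)}^2+C\mn v_{(-1/2)}^2.$$
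Put $f=Pv+b(x,D)v$. Then $\mn{M^wv}_{(-1)}\le\mn f+C\mn v_{(-1)}$. Since $E$ has order zero, \eqref{comm} gives
$$(Q^wv,v)\le C\mn f\,\mn v+C\mn v_{(-1/2)}^2.$$
These inequalities imply \eqref{mainest}.

All symbols in the proof have order between $-1$ and $1$. The constants in the calculus therefore depend on a fixed number of their seminorms, and this number depends only on $n$. For $k$ large enough, independently of $R$, these seminorms are bounded in terms of $R$ and $|L|_k$. This completes the proof.
\end{proof}

\appendix

\section{Solvability of the nonlinear equation}

We use a version of the Nash--Moser iteration, close to the one in \cite{SR}. The order of the high norm is allowed to increase slowly with the number of steps.

\begin{thm}\label{appthm}
Let $u_*$ be a $C^\infty$ map into $\br^d$ which is nondegenerate at $0$, and assume that its symbol \eqref{Mdef} is admissible. Then there exist $\delta>0$, $\varepsilon_1>0$ and an integer $s_0$ with the following property. For every symmetric tensor $g\in C^\infty(\overline B_\delta)$ with $\mn{g-\Phi(u_*)}_{H^{s_0}(B_\delta)}\le\varepsilon_1$ there is a $C^\infty$ map $u$ with $\Phi(u)=g$ in $B_\delta$.
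\end{thm}

\begin{proof}
We consider $u=u_*+w$, where $w\in H^s(\br^n)$ for all $s$. Multiply the coefficients in \eqref{Ldef}, and those in the formula for $y$, by a fixed cutoff function. It is to be equal to $1$ near $0$ and supported in a small ball where $u_*$ is nondegenerate. Choose $\delta$ in Proposition~\ref{solvprop} so small that the cutoff is $1$ on $B=B_\delta$.

By Sobolev's inequality and the usual estimates for composite functions, there are $\varepsilon_0>0$ and an integer $l\ge n$ with the following property. If $\mn w_{(l)}\le\varepsilon_0$, then $L\in\cU$, and all the coefficients $c$ satisfy
$$|c|_k\le C,\qquad |c|_{s+k}\le C_s(1+\mn w_{(s+l)}).$$
Assume that $\Lambda\ge C_s$ and $C_s(1+\mn w_{(s+l)})\le\Lambda^s$. Interpolation gives $|c|_{j+k}\le C_s\Lambda^j$ for $0\le j\le s$. By Leibniz' rule, multiplication by $c$ or $\partial c$ is then bounded for the norm in \eqref{tame}.

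Given $f\in C^\infty(\overline B)$, extend it to $\br^n$ by Stein's extension operator. Solve \eqref{Ldef} by Proposition~\ref{solvprop} and then \eqref{alg}, writing $c\,\partial v=\partial(cv)-(\partial c)v$. We obtain $y$ with $\Phi'(u)y=f$ in $B$ and
\begin{equation}\label{inv}
\mn y_{(-1)}+\Lambda^{-s}\mn y_{(s-1)}\le C_s\big(\mn f_{L^2(B)}+\Lambda^{-s}\mn f_{H^s(B)}\big).
\end{equation}

Put $K=2l+6$, $s_0=20(l+1)$ and $\theta_{j+1}=\theta_j^{3/2}$, where $\theta_0$ will be large. We shall construct $w_j$ and integers $s_j$, starting from $w_0=0$, with $s_j\le s_{j+1}\le s_j+1$. The Fourier transform of $w_j$ will be supported where $|\xi|\le\theta_j$, and $f_j=g-\Phi(u_*+w_j)$ will satisfy
\begin{equation}\label{ind}
\mn{f_j}_{L^2(B)}\le\theta_j^{-K},\qquad\mn{w_j}_{(s_j+l)}\le\theta_j^K,\qquad\mn{w_j}_{(l)}\le\sum_{i<j}\theta_i^{-1}.
\end{equation}
We require that $\sum\theta_i^{-1}\le\varepsilon_0$, and we take $\varepsilon_1=\theta_0^{-K}$. Then \eqref{ind} holds for $j=0$.

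Assume \eqref{ind}, and write $s=s_j$ and $\theta=\theta_j$. The constants below depend only on $s$ and on a bound for $\mn g_{H^s(B)}$. We have $\mn{f_j}_{H^s(B)}\le C\theta^K$. If $\theta$ is large we can use \eqref{inv} with $\Lambda^s=\theta^{2K}$. This gives $y_j$ with $\Phi'(u_*+w_j)y_j=f_j$ in $B$ and
$$\mn{y_j}_{(-1)}\le C\theta^{-K},\qquad\mn{y_j}_{(s-1)}\le C\theta^K.$$
By interpolation,
\begin{equation}\label{small}
\mn{y_j}_{(t)}\le C\theta^{-9K/10}\qquad\text{when }0\le t\le s/20-1,
\end{equation}
which includes $t=l$.

Let $\Pi$ be the projection on the frequencies $|\xi|\le\theta$, and put $w_{j+1}=w_j+\Pi y_j$. Then
$$\mn{w_{j+1}}_{(s+1+l)}\le C\theta^{K+l+2}=C\theta^{3K/2-1}.$$
Since $\Phi$ is quadratic, we have in $B$
$$f_{j+1}=\Phi'(u_*+w_j)(1-\Pi)y_j-\Phi(\Pi y_j).$$
As $s\ge3K+2$, it follows that
$$\mn{f_{j+1}}_{L^2(B)}\le C\big(\theta^{K+2-s}+\theta^{-9K/5}\big)\le2C\theta^{-9K/5}.$$
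Hence there is a number $\theta(s)$ such that \eqref{ind} holds for $j+1$, with either choice of $s_{j+1}$, provided that $\theta_j\ge\theta(s_j)$. We also take $\theta(s)$ so large that the right hand side of \eqref{small} is then at most $\theta^{-1}$.

The number $\theta(s_0)$ can be chosen independently of $g$, and we take $\theta_0\ge\theta(s_0)$. We put $s_{j+1}=s_j+1$ if $\theta_{j+1}\ge\theta(s_j+1)$, and $s_{j+1}=s_j$ otherwise. The induction then continues, and $s_j\to\infty$. For every $t$ we get $\mn{y_j}_{(t)}\le\theta_j^{-1}$ when $j$ is large. Thus $w_j$ converges in every $H^t$ to a limit $w$, and $\Phi(u_*+w)=g$ in $B$ by \eqref{ind}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bl} G. Blekherman, \emph{Nonnegative polynomials and sums of squares}, J. Amer. Math. Soc. \textbf{25} (2012), 617--635.

\bibitem{BGY} R. Bryant, P. Griffiths and D. Yang, \emph{Characteristics and existence of isometric embeddings}, Duke Math. J. \textbf{50} (1983), 893--994.

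\bibitem{CCSWY} G.-Q. Chen, J. Clelland, M. Slemrod, D. Wang and D. Yang, \emph{Isometric embedding via strongly symmetric positive systems}, Asian J. Math. \textbf{22} (2018), 1--40.

\bibitem{De} N. Dencker, \emph{Sufficient conditions for solvability of operators of subprincipal type}, arXiv:2403.19054.

\bibitem{GY} J. Goodman and D. Yang, \emph{Local solvability of nonlinear partial differential equations of real principal type}, preprint, 1988.

\bibitem{Gr} R. E. Greene, \emph{Isometric embeddings of Riemannian and pseudo-Riemannian manifolds}, Mem. Amer. Math. Soc. \textbf{97}, 1970.

\bibitem{HH} Q. Han and J.-X. Hong, \emph{Isometric embedding of Riemannian manifolds in Euclidean spaces}, Math. Surveys Monogr. \textbf{130}, Amer. Math. Soc., 2006.

\bibitem{HK1} Q. Han and M. Khuri, \emph{On the local isometric embedding in $\br^3$ of surfaces with Gaussian curvature of mixed sign}, Comm. Anal. Geom. \textbf{18} (2010), 649--704.

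\bibitem{HK2} Q. Han and M. Khuri, \emph{The linearized system for isometric embeddings and its characteristic variety}, Adv. Math. \textbf{230} (2012), 263--293.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{MU} G. Mendoza and G. Uhlmann, \emph{A sufficient condition for local solvability for a class of operators with double characteristics}, Amer. J. Math. \textbf{106} (1984), 187--217.

\bibitem{NM} G. Nakamura and Y. Maeda, \emph{Local smooth isometric embeddings of low-dimensional Riemannian manifolds into Euclidean spaces}, Trans. Amer. Math. Soc. \textbf{313} (1989), 1--51.

\bibitem{OAI} OpenAI, \emph{A smooth metric with no local isometric immersion into three-space}, preprint, 2026, \texttt{github.com/openai/math}.

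\bibitem{Po} T. E. Poole, \emph{The local isometric embedding problem for 3-dimensional Riemannian manifolds with cleanly vanishing curvature}, Comm. Partial Differential Equations \textbf{35} (2010), 1802--1826.

\bibitem{SR} X. Saint Raymond, \emph{A simple Nash--Moser implicit function theorem}, Enseign. Math. \textbf{35} (1989), 217--226.

\end{thebibliography}

\end{document}
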